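\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[top=2.5cm,bottom=2.5cm]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\fs}{\mathfrak{s}}

\begin{document}

\title[Extensive chaos in anharmonic chains]
{Extensive chaos in anharmonic chains with conservative noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a periodic chain of $N$ oscillators whose Hamiltonian dynamics is perturbed by a local diffusion of strength $\gamma$ which conserves energy and momentum (the Basile--Bernardin--Olla model). We prove that, at every temperature and for every $\gamma>0$, the sum of the positive Lyapunov exponents is of exact order $N$, and that a fixed fraction of the exponents exceeds a positive constant independent of $N$. The result holds for a general class of anharmonic interactions, including the Fermi--Pasta--Ulam--Tsingou and Toda potentials. For the harmonic chain with the same noise all exponents vanish.
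\end{abstract}

\maketitle

\section{Introduction}

Let $r_i$ and $p_i$, $i\in\mathbb{Z}/N\mathbb{Z}$, be the elongations of the springs and the momenta of the particles in a chain with energy
\[
H=\sum_i\Big(\tfrac12p_i^2+V(r_i)\Big).
\]
For polynomial $V$ this is the Fermi--Pasta--Ulam--Tsingou (FPUT) chain. Since the computations of Livi, Politi and Ruffo \cite{LPR}, its chaos has been expected to be \emph{extensive}: at a fixed temperature, the sum of the positive Lyapunov exponents should be proportional to $N$.

The rigorous statistical mechanics of such chains is usually developed after adding a noise which respects their conservation laws \cite{FFL,LO,BBO}. In the presence of noise one has the following version of Furstenberg's criterion \cite{F}.

\begin{theorem}[Carverhill \cite{C}, Baxendale \cite{Bax}]\label{ThmCB}
Let $\Phi_t$ be the flow of a Stratonovich equation with smooth divergence-free coefficients on a closed manifold, and let the volume be ergodic. If the top Lyapunov exponent is zero, then there is a measurable family of probability measures on the projectivized tangent spaces which is almost surely invariant under $D\Phi_t$.
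\end{theorem}

This criterion concerns one manifold at a time. Even when the invariant family can be excluded, it says nothing about the size of the exponents as the dimension grows.

In this paper we prove that chaos is extensive for the chain with the energy and momentum conserving diffusion of Basile, Bernardin and Olla \cite{BBO}. If $\gamma$ is the strength of the noise, then the sum of the positive exponents is at least $c\min(\gamma,\gamma^{-1})N$. The result is not perturbative:

\begin{itemize}
\item The temperature, the tension and the strength of the noise are arbitrary.
\item Apart from smoothness and integrability conditions, we only ask that $V$ is not quadratic on any interval. It need not be convex, and the Hamiltonian flow may be completely integrable.
\item The estimate holds at every finite time, uniformly in $N$. Thus the limits $t\to\infty$ and $N\to\infty$ may be taken in either order.
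\item No ergodicity or hypoellipticity is assumed.
\end{itemize}

The noise acts by isometries, so it produces no growth by itself. Our constant $c$ comes from a compactness argument and is not explicit. The deterministic FPUT problem, $\gamma=0$, remains open.

\subsection{Motivation}

There are three reasons to look for bounds which are uniform in $N$.

1. By the entropy formula of Ledrappier and Young \cite{LY}, the sum of the positive exponents on a regular energy surface is the Kolmogorov--Sinai entropy of the motion given the noise. Whether such quantities are proportional to the volume is a basic question about extended systems; see Ruelle \cite{Ru} and Sinai \cite{Si}.

2. The butterfly effect is the assertion that a perturbation of one particle grows exponentially, at a rate which does not deteriorate with the size of the system. It follows from our estimate (section \ref{SecButterfly}).

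3. Integrable systems with noise, the Toda chain in particular, serve in physics as models for weak chaos in the FPUT chain \cite{LK,Gf}.

\subsection{Some history: positive exponents in high dimension}

Extensive entropy is classical for hard spheres \cite{SC}, where the geometry provides invariant cones. For FPUT chains the evidence is numerical; see \cite{LPR,BPP,PF}.

Several quantitative forms of Theorem \ref{ThmCB} are known. Bedrossian, Blumenthal and Punshon-Smith \cite{BBPS} express the top exponent through a Fisher information on the projective bundle, and deduce its positivity for the weakly damped Lorenz-96 model in a fixed dimension. Liu, Liu and Zhang \cite{LLZ} treat volume-preserving flows on a compact $n$-dimensional manifold under a H\"ormander condition. Their lower bound for the top exponent depends on the noise strength in the same way as ours, but it contains the factor $1/n$ and constants which depend on the whole system. Blumenthal, Xue and Yang \cite{BXY} estimate all the exponents of finitely many randomly perturbed coupled standard maps when the nonlinearity is large. None of these results gives a bound for the chain which is uniform in $N$, and we know of no such bound even for its top exponent.

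Our proof uses several existing ideas. That slow growth forces almost invariance is the principle behind \cite{F,Vi,Le}. Goldsheid \cite{G} makes it uniform over a family of matrix distributions by passing to a limit measure which is invariant under the quotients $g\tilde g^{-1}$ of admissible matrices. Section \ref{SecRigid} uses a compactness argument of this kind, with differences of vector fields in place of quotients. Invariance under both the noise and the Hamiltonian field was exploited in \cite{FFL,LO} to classify stationary states. The comparison of forward and backward stochastic integrals in section \ref{SecEntropy} goes back to F\"ollmer \cite{Fo} and Lyons--Zheng \cite{LZ}, and Lemma \ref{LemmaNorris} is a stationary analogue of Norris's lemma \cite{N}.

Two further ingredients remove the dependence on $N$. The first is a Gaussian law for the tangent vector, chosen with knowledge of the whole trajectory, whose entropy cost per unit time is asymptotically at most the \emph{sum} of the positive exponents. The second is an estimate which shows that this vector, seen from a typical site, is not dominated by its values at distant sites.

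\subsection{Organization of the paper}
Section \ref{SecMR} contains the definitions and the main results, Theorems \ref{Thm1} and \ref{Thm2}. Applications are given in section \ref{SecAppl}. In section \ref{SecEntropy} we reduce Theorem \ref{Thm2} to the non-existence of almost invariant measures, Theorem \ref{ThmTechn}. The latter is proved in sections \ref{SecProfile} and \ref{SecRigid}. Theorem \ref{Thm1} is deduced in section \ref{SecGibbs}. Two elementary estimates are proved in the Appendix.

\subsection{Some notation and conventions}
Throughout, $N\ge30$. Sites belong to $\mathbb{Z}/N\mathbb{Z}$, and $|i|$ is the distance from $i$ to $0$. For $p\in\R^N$ we put $(\nabla p)_i=p_{i+1}-p_i$. The transpose of a matrix $U$ is $U^*$. We write
\[
\gamma_*=\min(\gamma,\gamma^{-1}).
\]
The positive constants $c$ and $C$ may change from line to line. They never depend on $N$, $\gamma$ or time.

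\section{Main results}\label{SecMR}

\subsection{The setup}

\subsubsection{The chain}
Put $F_i(r)=V'(r_i)-V'(r_{i-1})$. For each site $a$ define an antisymmetric matrix $A_a$ by
\[
(A_ap)_{a-1}=p_a-p_{a+1},\quad (A_ap)_a=p_{a+1}-p_{a-1},\quad (A_ap)_{a+1}=p_{a-1}-p_a,
\]
the other components being zero. Thus $e^{tA_a}$ rotates three consecutive momenta about the axis $(1,1,1)$. Its period is $\tau=2\pi/\sqrt3$, and at time $\tau/3$ it permutes the three momenta cyclically. The state $x=(r,p)\in\R^{2N}$ solves the Stratonovich equation
\begin{equation}\label{SDE}
dr=\nabla p\,dt,\qquad dp=F(r)\,dt+\sqrt{2\gamma}\sum_aA_ap\circ dW^a,
\end{equation}
where the $W^a$ are independent Brownian motions. We always assume:

\smallskip
I. $V\in C^\infty(\R)$, $V(r)\to+\infty$ as $|r|\to\infty$, and $V'''$ does not vanish identically on any interval.
\smallskip

Equation \eqref{SDE} conserves $\sum r_i$, $\sum p_i$ and $H$. The sublevel sets of $H$ are compact and the coefficients are divergence-free. Hence \eqref{SDE} generates a flow $\Phi_t$ of volume-preserving diffeomorphisms \cite{Ku}. We write $x_t=\Phi_t(x_0)$ and $U_t=D\Phi_t(x_0)$.

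\subsubsection{Invariant measures}
Put
\[
X(r,p)=1+|r|+|p|+|V''(r)|+|V'''(r)|+\big|\log|V''(r)|\big|,\qquad X_i=X(r_i,p_i).
\]

\begin{definition}
Let $M\ge1$. A probability measure $\mu$ on $\R^{2N}$ is \emph{$M$-admissible} if for every $t$ it is almost surely preserved by $\Phi_t$, and
\begin{equation}\label{Adm}
\frac1N\sum_i\int X_i^6\,d\mu\le M,\qquad \frac1N\sum_i\int(p_{i+1}-p_i)^2\,d\mu\ge\frac1M.
\end{equation}
\end{definition}

The main example is the Gibbs measure $\mu_\beta$, $\beta>0$, whose density is proportional to $e^{-\beta H}$. When we use it, we assume:

\smallskip
II. $\int_\R X(r,0)^{12}e^{-\beta V(r)}\,dr<\infty$.
\smallskip

Then $\mu_\beta$ is $M$-admissible with $M$ independent of $N$ and $\gamma$.

\subsubsection{The exponents}
Let $x_0$ have an admissible law $\mu$ and be independent of $W$. By the multiplicative ergodic theorem, the singular values of $U_t$ have exponential growth rates $\lambda_1\ge\dots\ge\lambda_{2N}$. These are functions of $x_0$ alone, and they are almost surely invariant under $\Phi_t$; see \cite{LQ}. The required integrability follows from \eqref{Volume} in the Appendix. Put
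\[
\hh(x)=\sum_k\max(\lambda_k(x),0),\qquad \cE_t(\mu)=\tfrac12\,\E\log\det(\Id+U_t^*U_t).
\]
The quantity $\frac12\log\det(\Id+U_t^*U_t)$ differs from $\max_k\log\|{\wedge^kU_t}\|$ by at most $N\log2$. The subadditive ergodic theorem therefore gives
\begin{equation}\label{Limit}
\lim_{t\to\infty}\frac{\cE_t(\mu)}t=\int\hh\,d\mu .
\end{equation}

\subsection{Main results}

\begin{theorem}\label{Thm1}
Suppose that I and II hold. For all $N$ and all $\gamma>0$ we have $\lambda_1(x)>0$ for Lebesgue almost every $x$. Moreover, there are $c,C>0$, depending only on $V$ and $\beta$, such that for all $x$ outside a set of $\mu_\beta$-measure at most $C/N$:

$\mathrm{(a)}$ $c\gamma_*N\le\hh(x)\le CN$;

$\mathrm{(b)}$ at least $c\gamma_*^2N$ of the exponents $\lambda_k(x)$ are larger than $c\gamma_*$.
\end{theorem}

Theorem \ref{Thm1} is a consequence of the next estimate, which holds at all times and for all admissible measures.

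\begin{theorem}\label{Thm2}
Suppose that I holds. For every $M$ there is $c=c(V,M)>0$ such that, for all $N$, all $\gamma>0$ and every $M$-admissible $\mu$,
\[
\cE_t(\mu)\ge c\,\gamma_*Nt\qquad\text{for all }t\ge0 .
\]
In particular, $\int\hh\,d\mu\ge c\gamma_*N$.
\end{theorem}

\noindent\textbf{Remarks.}
\begin{enumerate}
\item[1.] Anharmonicity is necessary. If $V(r)=r^2/2$, then $\Phi_t$ is an orthogonal linear map and all exponents vanish, whatever $\gamma$ is.
\item[2.] A condition such as the second one in \eqref{Adm} is also necessary. For strictly convex $V$, the point mass at the ground state is invariant and has zero exponents.
\item[3.] The measure in Theorem \ref{Thm2} may be singular. For instance, it may be carried by one energy surface.
\item[4.] The continuity of the noise is used in Lemma \ref{LemmaRatio}, and the one-dimensional geometry in \eqref{Schur} and Lemma \ref{LemmaTight}. We make no claim about exchanges of momenta at Poisson times or about lattices of higher dimension.
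\end{enumerate}

\section{Some applications of the main results}\label{SecAppl}

\subsection{The FPUT and Toda chains}
Let $V$ be a polynomial of even degree at least $4$ with positive leading coefficient, for example $V(r)=r^2/2+a_3r^3+a_4r^4$ with $a_4>0$. Then I holds. So does II, for every $\beta$, because all powers of $\log|V''|$ are locally integrable. Adding a linear term to $V$ changes the tension in the Gibbs state and leaves \eqref{SDE} unchanged. Hence Theorem \ref{Thm1} applies at every temperature and every tension.

The Toda potential $V(r)=e^{-r}+Pr$, where $P>0$ is the pressure, also satisfies I and II for every $\beta$. Without noise the chain is integrable and its exponents vanish almost everywhere. Theorem \ref{Thm1} shows that any $\gamma>0$ makes a positive fraction of them positive.

\subsection{Perturbations of a single site}\label{SecButterfly}

\begin{corollary}
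Suppose that I and II hold and that $x_0$ has law $\mu_\beta$. There is $c=c(V,\beta)>0$ such that for all $N$, $\gamma$, $t$ and every site $i$,
\[
\E\log\big(1+|\partial_{r_i}\Phi_t(x_0)|+|\partial_{p_i}\Phi_t(x_0)|\big)\ge c\gamma_*t .
\]
\end{corollary}

\begin{proof}
By Hadamard's inequality,
\[
\det(\Id+U_t^*U_t)\le\prod_i\big(1+|\partial_{r_i}\Phi_t|+|\partial_{p_i}\Phi_t|\big)^4 .
\]
The $N$ factors have the same distribution. It remains to take logarithms and apply Theorem \ref{Thm2}.
\end{proof}

\section{Proof of Theorem \ref{Thm2}}\label{SecEntropy}

We shall show that if $\cE_T(\mu)/(NT)$ is small, then some measure on the tangent bundle is almost invariant under each rotation and under the Hamiltonian field separately. Theorem \ref{ThmTechn} says that there is no such measure.

\subsection{Almost invariant measures}
Write a tangent vector as $v=(\rho,\eta)$, and put $z=(r,p,\rho,\eta)$. If $v_t=U_tv_0$, then $z_t=(x_t,v_t)$ solves
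\[
dz=Z\,dt+\sqrt{2\gamma}\sum_aR_a\circ dW^a,
\]
where
\[
Z=\big(\nabla p,\;F(r),\;\nabla\eta,\;DF(r)\rho\big),\qquad R_a=\big(0,\;A_ap,\;0,\;A_a\eta\big).
\]
We regard these vector fields also as differential operators. Put
\[
\zeta=\nabla\eta,\qquad u_i=V''(r_i)\rho_i,\qquad G_i=u_{i+1}-2u_i+u_{i-1}.
\]
Then
\begin{equation}\label{Zaction}
Z\rho_i=\zeta_i,\qquad Z\zeta_i=G_i,\qquad R_a\rho_i=0.
\end{equation}
The function $R_a\zeta_i$ is a linear combination of $\zeta_{a-1}$ and $\zeta_a$, and it vanishes unless $i\in\{a-2,\dots,a+1\}$.

A \emph{test function} is a smooth function of $(x,\rho,\zeta)$, defined for $(\rho,\zeta)\ne0$, which does not change when $(\rho,\zeta)$ is multiplied by a positive number. This class is preserved by $Z$, by $R_a$ and by the flow of $R_a$. A test function is bounded when $x$ stays in a compact set. The line $\{\rho=\zeta=0\}$ is fixed by $U_t$, so a process which starts off this line never meets it.

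\begin{definition}
Fix $M$. A probability measure $m$ on $\R^{4N}$ is \emph{$\epsilon$-invariant} if it has the following properties. It is invariant under the shift of the sites, and $m(\zeta_0=0)=0$. Its $x$-marginal has compact support and satisfies \eqref{Adm}. For every test function $\psi$ and every $a$,
\begin{align}
\Big|\int R_a\psi\,dm\Big|&\le\epsilon\|\psi\|,\label{CondR}\\
\Big|\int Z\psi\,dm\Big|&\le\epsilon\int\sup_v|\psi(x,v)|\,dm+\epsilon\Big(N\sum_i\|R_i\psi\|^2\Big)^{1/2}.\label{CondZ}
\end{align}
Here and below, the norm of a function is its norm in $L^2(m)$.
\end{definition}

\begin{theorem}\label{ThmTechn}
Suppose that I holds. There is $\epsilon_0=\epsilon_0(V,M)\in(0,1]$ such that no $\epsilon_0$-invariant measure exists, for any $N$.
\end{theorem}

\begin{lemma}\label{LemmaEntropy}
Let $\mu$ be $M$-admissible, shift-invariant and compactly supported. Let $T>0$ and
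\[
\delta=2\Big(\frac{\cE_T(\mu)}{\gamma NT}\Big)^{1/2}.
\]
Then there is an $\epsilon$-invariant measure with $\epsilon=\max(\delta,\gamma\delta,2/T)$.
\end{lemma}

We first derive Theorem \ref{Thm2} from these two statements.

\begin{proof}[Proof of Theorem \ref{Thm2}]
Averaging $\mu$ over the shifts changes neither its admissibility nor $\cE_T(\mu)$. Conditioning it on $\{H\le E\}$ with $E$ large gives a compactly supported $2M$-admissible measure, and at most doubles $\cE_T$. We may therefore assume that $\mu$ is as in Lemma \ref{LemmaEntropy}, with $2M$ in place of $M$.

If $T\ge2/\epsilon_0$, then Theorem \ref{ThmTechn} forces $\max(\delta,\gamma\delta)>\epsilon_0$. This means that $\cE_T(\mu)>\frac14\epsilon_0^2\gamma_*NT$. If $T\le2/\epsilon_0$, it suffices to note that $\cE_T(\mu)\ge N\log2$. Indeed, $1+s^2\ge2s$ for each singular value $s$ of $U_T$, and $\det U_T=1$. The last assertion follows from \eqref{Limit}.
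\end{proof}

\subsection{Proof of Lemma \ref{LemmaEntropy}}
Write $\cE=\cE_T(\mu)$ and $U=U_T$. There are three steps.

\smallskip
\textit{Step 1: three laws for the tangent vector.}
We define laws $P^+$, $P^-$ and $Q$ of the triple $(x_0,W,v_0)$. Under each of them $x_0$ has law $\mu$, and $W$ is an independent Brownian motion on $[0,T]$. Given $(x_0,W)$, the vector $v_0$ is centred Gaussian, with inverse covariance matrix
\[
\Id\ \text{ under }P^+,\qquad U^*U\ \text{ under }P^-,\qquad \Id+U^*U\ \text{ under }Q .
\]
Since $\det U=1$,
\[
\frac{dQ}{dP^+}=\det(\Id+U^*U)^{1/2}e^{-|v_T|^2/2},\qquad
\frac{dQ}{dP^-}=\det(\Id+U^*U)^{1/2}e^{-|v_0|^2/2}.
\]
So the three laws are equivalent, and the relative entropy of $Q$ with respect to either of $P^\pm$ is at most $\cE$. We shall use this through the entropy inequality
\begin{equation}\label{Ent}
\E_Qf\le\cE+\log\E_{P^\pm}e^f .
\end{equation}

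Let $m$ be the average over $t\in[0,T]$ of the law of $z_t$ under $Q$. It is shift-invariant and its $x$-marginal is $\mu$. Given $(x_0,W)$, the vector $v_t$ is a non-degenerate Gaussian, so $m(\zeta_0=0)=0$.

\smallskip
\textit{Step 2: forward and backward integrals.}
Under $P^+$ the point $z_0$ is independent of $W$, and $z_t$ is a function of $z_0$ and the increments of $W$ on $[0,t]$.

Under $P^-$ the point $z_T$ is independent of $W$. Indeed, given $W$, the point $x_T$ has law $\mu$ because $\Phi_T$ preserves $\mu$, and $v_T$ is an independent standard Gaussian vector. Moreover, $z_t$ is a function of $z_T$ and the increments of $W$ on $[t,T]$.

For a family of test functions $\boldsymbol\psi=(\psi_a)$ we can therefore form the integral $\sum_a\int_0^T\psi_a(z_t)\,dW^a_t$ in two ways. Let $I^+$ be the forward It\^o integral, defined under $P^+$, and let $I^-$ be the backward It\^o integral, defined under $P^-$. They are the limits of the left and right Riemann sums, in probability with respect to any of the three equivalent laws. Their mean is the Stratonovich integral. Their difference is a quadratic covariation:
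\begin{equation}\label{Cov}
I^--I^+=\sqrt{2\gamma}\int_0^T\sum_a(R_a\psi_a)(z_t)\,dt .
\end{equation}

For real $\theta$ let
\[
f=\theta I^\pm-\frac{\theta^2}2\int_0^T\sum_a\psi_a(z_t)^2\,dt .
\]
The integrands are bounded, so $\E_{P^\pm}e^f=1$. Also, $|I^\pm|$ has exponential moments under $P^\pm$ and is thus $Q$-integrable. Applying \eqref{Ent} and optimizing in $\theta$, we get
\begin{equation}\label{Ibound}
|\E_QI^\pm|\le\sqrt{2\cE T}\,\Big(\sum_a\|\psi_a\|^2\Big)^{1/2}.
\end{equation}

\smallskip
\textit{Step 3: the two inequalities.}
Let $\psi$ be a test function. First take for $\psi_a$ the shift of $\psi$ by $a$. By \eqref{Cov}, \eqref{Ibound} and shift invariance,
\[
\sqrt{2\gamma}\,TN\Big|\int R_0\psi\,dm\Big|\le2\sqrt{2\cE TN}\,\|\psi\| .
\]
This is \eqref{CondR} with the constant $\delta$, for $a=0$ and hence for all $a$.

Next take $\psi_a=R_a\psi$. The Stratonovich chain rule reads
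\[
\psi(z_T)-\psi(z_0)=\int_0^TZ\psi(z_t)\,dt+\sqrt{2\gamma}\,\frac{I^++I^-}2 .
\]
Taking the expectation under $Q$ and using \eqref{Ibound}, we obtain
\[
\Big|\int Z\psi\,dm\Big|\le\frac2T\int\sup_v|\psi|\,d\mu+2\Big(\frac{\gamma\cE}T\Big)^{1/2}\Big(\sum_a\|R_a\psi\|^2\Big)^{1/2}.
\]
Since $2(\gamma\cE/T)^{1/2}=\gamma\delta\sqrt N$, this proves \eqref{CondZ}. \qed

\section{The spatial profile of the tangent vector}\label{SecProfile}

We want to look at $v$ in a fixed window and let $\epsilon\to0$, with $N$ possibly unbounded. The limit would carry no information if $v$ were negligible in the window compared with its values outside. Lemma \ref{LemmaTight} below excludes this.

In this section $m$ is an $\epsilon$-invariant measure with $\epsilon\le1$, and $K\ge e^{12}$ is a parameter to be chosen later. Unless stated otherwise, constants depend only on $M$ and $K$.

\subsection{Weighted norms}
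Put
\[
w_i=\rho_i^2+\zeta_i^2,\qquad n_i^2=\sum_jK^{-|i-j|}w_j,\qquad b_i=\sum_{|j-i|\le10}w_j .
\]
Then $n_{i\pm1}^2\le Kn_i^2$ and
\begin{equation}\label{bsum}
\sum_jK^{-|i-j|}b_j\le Cn_i^2 .
\end{equation}
The influence of site $a$ on the normalization at site $i$ is measured by
\[
\kappa_{ia}=K^{-|i-a|}\,\frac{b_ib_a}{n_i^4}.
\]
We show in section \ref{AppSchur} that, whenever $(\rho,\zeta)\ne0$,
\begin{equation}\label{Schur}
\sum_a\kappa_{ia}\le C,\qquad\sum_i\kappa_{ia}\le C .
\end{equation}

Put $\bX_i=\sum_{|j-i|\le10}X_j$, $\bX=\bX_0$ and $\Gamma=\sum_a\kappa_{0a}X_a$. By \eqref{Adm}, \eqref{Schur} and shift invariance,
\begin{equation}\label{Moments}
\int\bX^6dm\le C,\qquad
\int\Gamma^2dm\le C\int\sum_a\kappa_{0a}X_a^2\,dm=C\int X_0^2\sum_i\kappa_{i0}\,dm\le C .
\end{equation}
From \eqref{Zaction} and the description of $R_a\zeta_j$ we have $|R_aw_j|\le Cb_a\mathbf 1_{|j-a|\le2}$ and $|Zw_j|\le C\sum_{|a-j|\le1}X_ab_a$. Summing over $j$ gives
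\begin{equation}\label{Dn}
\frac{b_0}{n_0^2}\,|R_a\log n_0|\le C\kappa_{0a},\qquad\frac{b_0}{n_0^2}\,|Z\log n_0|\le C\Gamma .
\end{equation}

The next lemma removes the factor $N$ from \eqref{CondZ}.

\begin{lemma}\label{LemmaLocal}
Suppose that a test function $\psi$ and a number $L$ satisfy
\[
|\psi|\le L\bX^3,\qquad|R_a\psi|\le L\bX^3\big(\mathbf 1_{|a|\le10}+\kappa_{0a}\big)\quad\text{for all }a .
\]
Then $|\int Z\psi\,dm|\le CL\epsilon$.
\end{lemma}

\begin{proof}
Let $\Psi$ be the sum of the $N$ shifts of $\psi$. Then
\[
|R_a\Psi|\le L\sum_i\bX_i^3\big(\mathbf 1_{|i-a|\le10}+\kappa_{ia}\big).
\]
By \eqref{Schur} and Schur's test, $\sum_a(R_a\Psi)^2\le CL^2\sum_i\bX_i^6$. So the right-hand side of \eqref{CondZ} for $\Psi$ is at most $CL\epsilon N$. The left-hand side equals $N|\int Z\psi\,dm|$.
\end{proof}

\subsection{Neighbouring momenta}

\begin{lemma}\label{LemmaRatio}
$\int\big|\log|\zeta_1/\zeta_0|\big|\,dm\le C_0$, where $C_0$ is an absolute constant.
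\end{lemma}

\begin{proof}
Let $\ell=|\log|\zeta_1/\zeta_0||$ where $\zeta_0\zeta_1\ne0$, and $\ell=0$ elsewhere. We have $R_1\zeta_0=\zeta_0+2\zeta_1$ and $R_1\zeta_1=-2\zeta_0-\zeta_1$. Hence, along an orbit of $R_1$, the pair $(\zeta_0,\zeta_1)$ is a constant multiple of $(\cos\vartheta,\cos(\vartheta+2\pi/3))$, where $\dot\vartheta=\sqrt3$. The mean of $\ell$ over any orbit is therefore at most an absolute constant $C_1$.

Let $\chi$ be a test function with $0\le\chi\le\ell$, and let $\bar\chi\le C_1$ be its mean over the orbits. The test function $\psi=\tau^{-1}\int_0^\tau t\,\chi\circ e^{tR_1}\,dt$ satisfies $R_1\psi=\chi-\bar\chi$ and $0\le\psi\le\tau C_1$. By \eqref{CondR}, $\int\chi\,dm\le(1+\tau)C_1$. Now let $\chi$ increase to $\ell$.
\end{proof}

\subsection{Forces and momenta}
The noise does not act on $\rho$, so Lemma \ref{LemmaRatio} does not prevent $\rho$ from having high peaks. We use instead the fact that a large force $G_i$ does not allow $\zeta$ to remain small near $i$. Put $s_i^2=\sum_{|j-i|\le2}\zeta_j^2$.

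\begin{lemma}\label{LemmaNorris}
For $0<\theta\le1$,
\[
m\big(s_0\le\theta n_0,\ |G_0|\ge\theta^{1/16}n_0\big)\le C\theta^{1/4}.
\]
\end{lemma}

\begin{proof}
Put $g=G_0/n_0$, $y=\zeta_0/n_0$ and $\sigma=s_0/n_0$. Consider the test function
\[
\psi=g^3\,\Theta(y,\sigma),\qquad\Theta=\frac yD,\qquad D=(\theta^2+y^2+\sigma^4)^{1/2}.
\]
The partial derivatives are $\Theta_y=(\theta^2+\sigma^4)/D^3$ and $\Theta_\sigma=-2y\sigma^3/D^3$. Each of $\theta$, $|y|$, $\sigma^2$ is at most $D$, and hence
\[
|\Theta|\le1,\quad 0\le\sigma\Theta_y\le\theta^{-1/2},\quad|\Theta_\sigma|\le2\theta^{-1/2},\quad|3\Theta+y\Theta_y+\sigma\Theta_\sigma|\le6 .
\]
We also have $|g|\le C\bX$ and $|g|^3\le C\bX^3b_0/n_0^2$. If $Y$ is $Z$ or $R_a$, then
\[
Y\psi=g^3\Theta_y\frac{Y\zeta_0}{n_0}+g^3\Theta_\sigma\frac{Ys_0}{n_0}+3g^2\Theta\frac{YG_0}{n_0}
-g^3(3\Theta+y\Theta_y+\sigma\Theta_\sigma)\,Y\log n_0 ,
\]
where the second term is read as zero if $s_0=0$.

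Take $Y=R_a$. Then $R_aG_0=0$, $|R_a\zeta_0|\le Cs_0$ and $|R_as_0|\le Cn_0$, and the last two functions vanish for $|a|>10$. Together with \eqref{Dn}, this shows that Lemma \ref{LemmaLocal} applies with $L=C\theta^{-1/2}$. Thus $|\int Z\psi\,dm|\le C\theta^{-1/2}$.

Now take $Y=Z$. Then $Z\zeta_0=G_0$, $|Zs_0|\le C\bX n_0$ and $|ZG_0|\le C\bX^2n_0$. Using \eqref{Dn} again, we find
\[
|Z\psi-g^4\Theta_y|\le C\theta^{-1/2}\bX^4+C\bX^3\Gamma .
\]
By \eqref{Moments} it follows that $\int g^4\Theta_y\,dm\le C\theta^{-1/2}$. The integrand is non-negative. On the event in the statement we have $D^2\le3\theta^2$, so $\Theta_y\ge1/(6\theta)$, and $g^4\ge\theta^{1/4}$. This gives the claim.
\end{proof}

\subsection{A typical window is not negligible}

\begin{lemma}\label{LemmaTight}
For every $\alpha\in(0,1)$ there are $K=K(\alpha)$ and $c_0=c_0(\alpha,M)>0$ such that
\[
m\big(w_{-1}+w_0+w_1\ge c_0n_0^2\big)\ge1-\alpha .
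\]
\end{lemma}

\begin{proof}
Let $L\ge1$, $\theta_j=e^{-L-|j|}$ and $\Lambda_j=V''(r_j)^2+V''(r_j)^{-2}$. Consider the events
\begin{align*}
\Omega_1&=\{|\zeta_j|\le K^{|j|/8}|\zeta_0|\text{ for all }j\},\\
\Omega_2&=\{\Lambda_j\le\theta_j^{-1/100}\text{ for all }j\},\\
\Omega_3&=\{\text{for each $j$, either }s_j>\theta_jn_j\text{ or }|G_j|<\theta_j^{1/16}n_j\}.
\end{align*}
Apply the maximal ergodic inequality, for the shift and for its inverse, to the function in Lemma \ref{LemmaRatio}. It gives $m(\Omega_1^c)\le16C_0/\log K$. Fix $K\ge e^{12}$ so that this is at most $\alpha/2$. Since $\log\Lambda_j\le2X_j$, Markov's inequality and Lemma \ref{LemmaNorris} give
\[
m(\Omega_2^c)+m(\Omega_3^c)\le C\sum_j\big((L+|j|)^{-6}+\theta_j^{1/4}\big).
\]
This is at most $\alpha/2$ for all large $L$. We now work on $\Omega_1\cap\Omega_2\cap\Omega_3$, with constants independent of $L$.

Put $\tilde w_j=u_j^2+\zeta_j^2$, so that $\Lambda_j^{-1}w_j\le\tilde w_j\le\Lambda_jw_j$. Let $k$ be a site at which $K^{-|j|/2}\tilde w_j$ is maximal. Then
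\begin{equation}\label{Peak}
\tilde w_j\le K^{(|j|-|k|)/2}\,\tilde w_k\qquad\text{for all }j .
\end{equation}
Insert this into the definitions of $n_k$ and $n_0$, and use $\Omega_2$ and $\theta_j\ge\theta_ke^{-|j-k|}$. Summing the geometric series, we get
\begin{equation}\label{Norms}
n_k^2\le C\theta_k^{-1/100}\tilde w_k,\qquad
n_0^2\le C\theta_0^{-1/100}K^{-|k|/2}\tilde w_k\le C\theta_k^{-1/50}K^{-|k|/2}w_k .
\end{equation}
If $|k|\le1$, the second inequality is what we need.

Let $|k|\ge2$, and let $i$ be a neighbour of $k$ with $|i|=|k|-1$. Then $G_i=u_k-2u_i+u_{i'}$, where $|i'|=|k|-2$, and $s_i\ge|\zeta_k|$. By \eqref{Peak} and the first inequality in \eqref{Norms},
\[
|G_i|+s_i\ge(1-3K^{-1/4})\,\tilde w_k^{1/2}\ge c\,\theta_i^{1/200}n_i .
\]
Fix $L$ so large that, in addition, $c\,\theta^{1/200}>\theta^{1/16}+\theta$ for all $0<\theta\le e^{-L}$. The definition of $\Omega_3$ then forces $s_i>\theta_in_i$, and so $s_i^2\ge c\,\theta_k^2w_k$. On the other hand, $s_i^2\le CK^{|k|/4}\zeta_0^2$ on $\Omega_1$. The second inequality in \eqref{Norms} now gives
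\[
n_0^2\le C\theta_k^{-3}K^{-|k|/4}\zeta_0^2\le Ce^{3L}w_0 ,
\]
where we used $K\ge e^{12}$.
\end{proof}

\section{Proof of Theorem \ref{ThmTechn}}\label{SecRigid}

The field $Z$ couples all the sites. But the difference between $Z$ and its image under a permutation of four neighbouring momenta involves only these four particles. We show that in the limit $\epsilon\to0$ these differences have a common invariant measure, and then that anharmonicity makes this impossible.

\subsection{Vector fields on a block of four particles}
Let $\fs\subset\R^N$ be the three-dimensional space of vectors which are supported on $\{1,2,3,4\}$ and have zero sum. We regard $B\in\mathrm{End}(\fs)$ as an operator on $\R^N$ which vanishes on $\fs^\perp$, and put
\[
Y_B=\big(\nabla B^*p,\;BF(r),\;\nabla B^*\eta,\;B\,DF(r)\rho\big).
\]
This is the tangent lift of the field $(\nabla B^*p,BF(r))$. Introduce the local variables
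\[
\bar x=(r_0,\dots,r_4,p_1,\dots,p_4),\qquad\bar v=(\rho_0,\dots,\rho_4,\zeta_0,\dots,\zeta_4).
\]
The field $Y_B$ gives a closed system of equations for $(\bar x,\bar v)$, linear in $\bar v$, and it annihilates all other $\rho_j$ and $\zeta_j$. We can therefore view it as a field on
\[
\cY=\R^9\times(\R^{10}\setminus\{0\}),
\]
independent of $N$. It conserves $\sum_{j=0}^4V(r_j)+\frac12\sum_{j=1}^4p_j^2$, whose derivative is $-F\cdot B^*p+p\cdot BF=0$. Hence it is complete.

Let $m$ be $\epsilon$-invariant, $\epsilon\le1$. Put
\[
n_*^2=\sum_{j\notin\{0,\dots,4\}}K^{-|j|}w_j ,
\]
and let $\nu_m$ be the law of $(\bar x,\bar v/n_*)$ under $m$. It is a probability measure on $\cY$.

\begin{lemma}\label{LemmaY}
For $\varphi\in C_c^\infty(\cY)$ and $B\in\mathrm{End}(\fs)$,
\[
\Big|\int Y_B\varphi\,d\nu_m\Big|\le C\sqrt\epsilon ,
\]
where $C$ depends only on $\varphi$, $B$, $V$, $M$ and $K$.
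\end{lemma}

\begin{proof}
The function $\psi=\varphi(\bar x,\bar v/n_*)$, extended by zero, is a test function. On its support the quantities $n_*$, $|\bar v|$, $n_0$ and $b_0^{1/2}$ are comparable. The bounds \eqref{Dn} were obtained term by term, so on this support they hold for $\log n_*$ as well. Consequently
\[
|R_a\psi|\le C\bX\big(\mathbf 1_{|a|\le10}+\kappa_{0a}\big),\qquad|Z\psi|\le C(\bX+\Gamma).
\]
By Lemma \ref{LemmaLocal} and \eqref{Moments},
\begin{equation}\label{Zpsi}
\Big|\int Z\psi\,dm\Big|\le C\epsilon,\qquad\|Z\psi\|\le C .
\end{equation}

Let $\pi$ be the matrix of an even permutation of $\{1,2,3,4\}$. It acts on $z$ by $(r,p,\rho,\eta)\mapsto(r,\pi p,\rho,\pi\eta)$. This action preserves $n_*$ and induces invertible linear maps of $\bar x$ and of $\bar v$. Hence \eqref{Zpsi} also holds for $\psi\circ\pi$. We have $\pi-\Id\in\mathrm{End}(\fs)$, and the chain rule gives
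\[
Z(\psi\circ\pi)=\chi\circ\pi,\qquad\text{where }\chi=Z\psi+Y_{\pi-\Id}\psi .
\]
In particular, $\|\chi\|+\|\chi\circ\pi\|\le C$.

The cycles $(1\,2\,3)$ and $(2\,3\,4)$ generate the alternating group. So the action of $\pi$ is a product of a bounded number of time-$\tau/3$ maps of $R_2$ and $R_3$. Integrating \eqref{CondR} along these flows, we see that
\[
\Big|\int(f\circ\pi-f)\,dm\Big|\le C\epsilon\sup|f|
\]
for every bounded test function $f$. Take $f=\epsilon^{-1/2}\tanh(\epsilon^{1/2}\chi)$. Since $|f-\chi|\le\epsilon^{1/2}\chi^2$, we get $|\int(\chi\circ\pi-\chi)\,dm|\le C\sqrt\epsilon$. Combined with \eqref{Zpsi} for $\psi$ and for $\psi\circ\pi$, this yields
\[
\Big|\int Y_{\pi-\Id}\psi\,dm\Big|\le C\sqrt\epsilon .
\]
Because $Y_B$ is linear in $\bar v$ and $Y_Bn_*=0$, we have $Y_B\psi=(Y_B\varphi)(\bar x,\bar v/n_*)$. This proves the lemma for $B=\pi-\Id$.

The representation of the alternating group on $\fs$ is absolutely irreducible. By Burnside's theorem, its image spans $\mathrm{End}(\fs)$. The operators $\pi-\Id$ therefore span a non-zero two-sided ideal of this simple algebra, that is, the whole algebra. Since $Y_B$ is linear in $B$, the lemma follows.
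\end{proof}

\subsection{Measures invariant under the local fields}
The next lemma is the only place where anharmonicity is used.

\begin{lemma}\label{LemmaRigid}
Let $\nu$ be a finite measure on $\cY$ such that $\int Y_B\varphi\,d\nu=0$ for all $B\in\mathrm{End}(\fs)$ and $\varphi\in C_c^\infty(\cY)$. Let $\mathcal S$ be the set of points of its support at which $p_1,\dots,p_4$ are not all equal. Then on $\mathcal S$
\[
\rho_0=\dots=\rho_4=0,\qquad\zeta_1=\zeta_2=\zeta_3=0 .
\]
\end{lemma}

\begin{proof}
The smooth fields $Y$ such that $\int Y\varphi\,d\nu=0$ for all $\varphi\in C_c^\infty(\cY)$ form a Lie algebra. The flow of any complete field in this algebra preserves $\nu$, and hence its support.

For $\xi,\be\in\fs$ write $Y_{\xi,\be}=Y_B$ with $B=\be\,\xi^*$. This is the tangent lift of
\[
\dot r=(\be\cdot p)\nabla\xi,\qquad\dot p=(\xi\cdot F)\,\be,
\]
where $\xi\cdot F=-\sum_jV'(r_j)(\nabla\xi)_j$. Let $\be,\be'\in\fs$ be orthonormal, and put
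\[
\omega(r)=\sum_{j=0}^4V''(r_j)(\nabla\xi)_j^2,\qquad Jp=(\be'\cdot p)\,\be-(\be\cdot p)\,\be' .
\]
We have $Y_{\xi,\be}(\be'\cdot p)=0$ and $Y_{\xi,\be}(\xi\cdot F)=-(\be\cdot p)\,\omega$, and likewise with $\be$ and $\be'$ exchanged. Taking tangent lifts commutes with brackets. So $[Y_{\xi,\be},Y_{\xi,\be'}]$ is the tangent lift of
\[
\dot r=0,\qquad\dot p=\omega(r)Jp .
\]
This is a rotation of the momenta whose angular velocity depends on the positions. The lifted flow is complete. It fixes $r$ and $\rho$, and
\[
\eta(t)=e^{t\omega J}\big(\eta+t\,(D\omega(r)\rho)\,Jp\big).
\]
The map $\nabla$ is injective on $\fs$. Hence $|\bar v(t)|\to\infty$ unless $(D\omega(r)\rho)Jp=0$. By the Poincar\'e recurrence theorem, $(D\omega(r)\rho)Jp=0$ holds $\nu$-almost everywhere. By continuity it holds on the whole support, for all $\xi,\be,\be'$.

At a point of $\mathcal S$ we can choose $\be,\be'$ with $Jp\ne0$. So the numbers $q_j=V'''(r_j)\rho_j$ satisfy $\sum_jq_j(\nabla\xi)_j^2=0$ for all $\xi\in\fs$. By polarization,
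\[
\sum_{j=0}^4q_j(\nabla\xi)_j(\nabla\xi')_j=0\qquad\text{for all }\xi,\xi'\in\fs .
\]
The space $\nabla\fs$ contains the vectors
\[
(1,-2,1,0,0),\qquad(0,1,-2,1,0),\qquad(0,0,1,-2,1).
\]
Pairing the first with the third gives $q_2=0$. Pairing the second with each of the other two gives $q_1=q_3=0$. Pairing the first and the third with themselves gives $q_0=q_4=0$. Thus
\begin{equation}\label{Third}
V'''(r_j)\rho_j=0\quad\text{on }\mathcal S,\qquad j=0,\dots,4 .
\end{equation}

An orbit of $Y_{\xi,\be}$ which starts in $\mathcal S$ stays in $\mathcal S$ for small times. Given a point of $\mathcal S$ and an index $j$, choose $\xi$ and $\be$ with $(\nabla\xi)_j\ne0$ and $\be\cdot p\ne0$. Then $\dot r_j\ne0$ at this point. By assumption I, there are arbitrarily small $t$ with $V'''(r_j(t))\ne0$. At these times $\rho_j(t)=0$ by \eqref{Third}, and so $\rho_j(0)=0$.

We have shown that $\rho_0,\dots,\rho_4$ vanish on $\mathcal S$. Differentiating this along $Y_{\xi,\be}$, we get $(\be\cdot\eta)\nabla\xi=0$ for all $\xi,\be\in\fs$. Hence $\eta_1=\dots=\eta_4$, that is, $\zeta_1=\zeta_2=\zeta_3=0$.
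\end{proof}

\subsection{End of the proof}
Put $\alpha=1/(256M^3)$ and take $K$ from Lemma \ref{LemmaTight}. Let $m$ be $\epsilon$-invariant with $\epsilon\le1$. By \eqref{Adm}, the second moment of $p_2-p_1$ is at least $1/M$, and its fourth moment is at most $16M$. The Paley--Zygmund inequality gives
\[
m\big((p_2-p_1)^2\ge1/(2M)\big)\ge4\alpha .
\]
By \eqref{Adm} and by Lemma \ref{LemmaTight}, shifted to the sites $2$ and $6$, each of the three inequalities
\[
|\bar x|\le C,\qquad w_1+w_2+w_3\ge c_0n_2^2,\qquad w_5+w_6+w_7\ge c_0n_6^2
\]
fails with probability at most $\alpha$. The third one implies $cn_0\le n_*\le n_0$, and we always have $|\bar v|\le Cn_0$. Hence $\nu_m(\mathcal K)\ge\alpha$, where
\[
\mathcal K=\Big\{(\bar x,\bar v)\in\cY:\ |\bar x|+|\bar v|\le C,\ \ |p_2-p_1|\ge c,\ \ \sum_{j=1}^3(\rho_j^2+\zeta_j^2)\ge c\Big\}
\]
is a compact set which depends only on $M$.

Suppose that the theorem is false. Then there are $\epsilon_l$-invariant measures $m_l$, on chains of arbitrary lengths $N_l$, with $\epsilon_l\to0$. A subsequence of $\nu_{m_l}$ converges vaguely on $\cY$ to a finite measure $\nu$, and $\nu(\mathcal K)\ge\alpha$. By Lemma \ref{LemmaY}, $\nu$ satisfies the hypothesis of Lemma \ref{LemmaRigid}. That lemma shows that the support of $\nu$ does not meet $\mathcal K$. This contradiction proves Theorem \ref{ThmTechn}. \qed

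\section{Proof of Theorem \ref{Thm1}}\label{SecGibbs}

Let $\mathcal A$ be a set of positive $\mu_\beta$-measure which is defined by a condition on the exponents. Since the exponents are almost surely invariant, $\Phi_t$ almost surely preserves $\mu_\beta(\,\cdot\mid\mathcal A)$. This measure is $M$-admissible for some $M$. By Theorem \ref{Thm2}, $\hh$ cannot vanish on $\mathcal A$. Thus $\lambda_1>0$ almost everywhere.

To obtain a constant independent of $N$, let $f$ be either of the averages $N^{-1}\sum X_i^6$ and $N^{-1}\sum(p_{i+1}-p_i)^2$. Since $\mu_\beta$ is a product measure, $f$ has a positive mean which does not depend on $N$. By II its variance is at most $C/N$. The Cauchy--Schwarz inequality gives
\[
\Big|\int f\,d\mu_\beta(\,\cdot\mid\mathcal A)-\int f\,d\mu_\beta\Big|\le\Big(\frac C{N\mu_\beta(\mathcal A)}\Big)^{1/2}.
\]
So there are $M$ and $C_2$, depending only on $V$ and $\beta$, such that $\mu_\beta(\,\cdot\mid\mathcal A)$ is $M$-admissible whenever $\mu_\beta(\mathcal A)\ge C_2/N$. Put $h=c(V,M)\gamma_*$ and $\mathcal A=\{\hh<hN\}$. Theorem \ref{Thm2} shows that $\mu_\beta(\mathcal A)<C_2/N$. This is the lower bound in (a).

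Next let $\bar a$ be the time average of $2N+2\sum_iV''(r_i)^2$ along the stationary process. By \eqref{Volume} and the Cauchy--Schwarz inequality, $\lambda_1+\dots+\lambda_k\le\sqrt{k\bar a}$ for all $k$. By the ergodic theorem, $\bar a$ is a conditional expectation of the function being averaged, so its mean and its variance are at most $CN$. Chebyshev's inequality shows that, outside a set of measure at most $C/N$,
\[
\lambda_1+\dots+\lambda_k\le C\sqrt{kN}\qquad\text{for all }k .
\]
This gives the upper bound in (a).

Finally, let $k$ be the number of exponents larger than $h/4$. Outside the two exceptional sets,
\[
hN\le\hh\le C\sqrt{kN}+2N\cdot\frac h4 .
\]
Hence $k\ge ch^2N$, which is (b). \qed

\section{Appendix}

\subsection{Proof of \eqref{Schur}}\label{AppSchur}
The first inequality follows from \eqref{bsum}. For the second, fix $a$; we may assume that $b_a>0$. For $0\le k\le N/2$ put $S_k=\sum_{j=0}^kK^jb_{a+j}$. By \eqref{bsum}, $K^{-k}S_k\le Cn_{a+k}^2$. Thus $\kappa_{aa}\le C$ and, for $k\ge1$,
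\[
\kappa_{a+k,a}\le C\,\frac{S_0(S_k-S_{k-1})}{S_k^2}\le CS_0\Big(\frac1{S_{k-1}}-\frac1{S_k}\Big).
\]
The sum over $k$ telescopes and is at most $C$. The sites $a-k$ are treated in the same way.

\subsection{An upper bound for the growth of volumes}
For $1\le k\le2N$,
\begin{equation}\label{Volume}
\log\|{\wedge^kU_t}\|\le\sqrt k\int_0^t\Big(2N+2\sum_iV''(r_i(s))^2\Big)^{1/2}ds .
\end{equation}
To see this, let $O_t$ be the linear flow obtained from \eqref{SDE} by deleting the drift. It is orthogonal. Let $\mathcal L(x)$ be the derivative of the drift $(\nabla p,F(r))$. Then $O_t^{-1}U_t$ solves a linear ordinary differential equation with matrix $O_t^{-1}\mathcal L(x_t)O_t$. The logarithmic derivative of a $k$-dimensional volume under this equation is the trace of that matrix over a $k$-dimensional subspace. Such a trace is at most $\sqrt k$ times the Hilbert--Schmidt norm of $\mathcal L(x_t)$, and the square of this norm is $2N+2\sum_iV''(r_i)^2$.

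\begin{thebibliography}{99}

\bibitem{BBO} G. Basile, C. Bernardin, S. Olla, \emph{Thermal conductivity for a momentum conservative model}, Comm. Math. Phys. 287 (2009), 67--98.

\bibitem{Bax} P. Baxendale, \emph{Lyapunov exponents and relative entropy for a stochastic flow of diffeomorphisms}, Probab. Theory Related Fields 81 (1989), 521--554.

\bibitem{BBPS} J. Bedrossian, A. Blumenthal, S. Punshon-Smith, \emph{A regularity method for lower bounds on the Lyapunov exponent for stochastic differential equations}, Invent. Math. 227 (2022), 429--516.

\bibitem{BPP} G. Benettin, S. Pasquali, A. Ponno, \emph{The Fermi--Pasta--Ulam problem and its underlying integrable dynamics: an approach through Lyapunov exponents}, arXiv:1801.05199.

\bibitem{BXY} A. Blumenthal, J. Xue, Y. Yang, \emph{Lyapunov exponents for random perturbations of coupled standard maps}, arXiv:2004.10626.

\bibitem{C} A. Carverhill, \emph{Furstenberg's theorem for nonlinear stochastic systems}, Probab. Theory Related Fields 74 (1987), 529--534.

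\bibitem{Fo} H. F\"ollmer, \emph{An entropy approach to the time reversal of diffusion processes}, Lecture Notes in Control and Inform. Sci. 69, Springer, 1985, 156--163.

\bibitem{FFL} J. Fritz, T. Funaki, J. L. Lebowitz, \emph{Stationary states of random Hamiltonian systems}, Probab. Theory Related Fields 99 (1994), 211--236.

\bibitem{F} H. Furstenberg, \emph{Noncommuting random products}, Trans. Amer. Math. Soc. 108 (1963), 377--428.

\bibitem{Gf} T. Goldfriend, \emph{Effective stochastic model for chaos in the Fermi--Pasta--Ulam--Tsingou chain}, arXiv:2107.12489.

\bibitem{G} I. Goldsheid, \emph{Exponential growth of products of non-stationary Markov-dependent matrices}, Int. Math. Res. Not. (2022).

\bibitem{Ku} H. Kunita, \emph{Stochastic Flows and Stochastic Differential Equations}, Cambridge University Press, 1990.

\bibitem{LK} K.-D. Nguyen Thu Lam, J. Kurchan, \emph{Stochastic perturbation of integrable systems: a window to weakly chaotic systems}, arXiv:1305.4503.

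\bibitem{Le} F. Ledrappier, \emph{Positivity of the exponent for stationary sequences of matrices}, Lecture Notes in Math. 1186, Springer, 1986, 56--73.

\bibitem{LY} F. Ledrappier, L.-S. Young, \emph{Entropy formula for random transformations}, Probab. Theory Related Fields 80 (1988), 217--240.

\bibitem{LQ} P.-D. Liu, M. Qian, \emph{Smooth Ergodic Theory of Random Dynamical Systems}, Lecture Notes in Math. 1606, Springer, 1995.

\bibitem{LLZ} Z. Liu, Z. Liu, L. Zhang, \emph{Lyapunov exponents of volume-preserving stochastic flows: quantitative lower bounds and positivity criteria}, arXiv:2612.31843.

\bibitem{LO} C. Liverani, S. Olla, \emph{Ergodicity in infinite Hamiltonian systems with conservative noise}, Probab. Theory Related Fields 106 (1996), 401--445.

\bibitem{LPR} R. Livi, A. Politi, S. Ruffo, \emph{Distribution of characteristic exponents in the thermodynamic limit}, J. Phys. A 19 (1986), 2033--2040.

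\bibitem{LZ} T. Lyons, W. Zheng, \emph{A crossing estimate for the canonical process on a Dirichlet space and a tightness result}, Ast\'erisque 157--158 (1988), 249--271.

\bibitem{N} J. Norris, \emph{Simplified Malliavin calculus}, Lecture Notes in Math. 1204, Springer, 1986, 101--130.

\bibitem{PF} A. Patra, S. Flach, \emph{Thermalization of weakly nonintegrable FPUT and Toda dynamics: a Lyapunov spectrum perspective}, arXiv:2603.22806.

\bibitem{Ru} D. Ruelle, \emph{Large volume limit of the distribution of characteristic exponents in turbulence}, Comm. Math. Phys. 87 (1982), 287--302.

\bibitem{Si} Ya. G. Sinai, \emph{A remark concerning the thermodynamical limit of the Lyapunov spectrum}, Internat. J. Bifur. Chaos 6 (1996), 1137--1142.

\bibitem{SC} Ya. G. Sinai, N. I. Chernov, \emph{Entropy of a gas of hard spheres with respect to the group of space-time translations}, Trudy Sem. Petrovsk. 8 (1982), 218--238.

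\bibitem{Vi} A. D. Virtser, \emph{On products of random matrices and operators}, Theory Probab. Appl. 24 (1979), 367--377.

\end{thebibliography}

\end{document}
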